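\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}

\title{Path-wise solutions of SDEs driven by any process with a L\'evy area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{{\it AMS 2020 subject classifications}. 60L20, 60H10, 60G17.}
\footnotetext{{\it Key words and phrases}. L\'evy area, Wong--Zakai approximation, stopping times, rough paths, geometric solution.}}

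\begin{abstract}
We characterise the adapted c\`adl\`ag processes $X$ in $\R^d$ for which every equation
$$
Y_t=Y_0+\int_0^t f(Y_s)\,dX_s
$$
with smooth $f$ can be solved by polygonal approximation along arbitrary stopping times. They are exactly the processes for which the signed areas of the polygons converge in probability. No semi-martingale, moment or $p$-variation hypothesis is made. The solutions are then automatically path-wise: outside one null set they exist and are unique for all $f\in\lip(\gamma)$, $\gamma>2$, and they form flows of homeomorphisms.

The criterion is also new for a single deterministic path, and it is met by paths whose $p$-variation is infinite for every $p$. We therefore extend Lyons' theorem for $p<3$ to such paths. What replaces $p$-variation is the variation of the area over intervals of size greater than $\eps$. We prove that the mere existence of the area forces this to be $O(\eps^{-\theta})$ for every $\theta>0$.
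\end{abstract}

\section*{Introduction}

This paper determines the processes $X$ for which the equation
\begin{equation}\label{e.1}
Y_t=Y_0+\int_0^t f(Y_s)\,dX_s,\qquad Y_0\in\R^e,\quad 0\le t\le T,
\end{equation}
can be solved by the method of Wong and Zakai \cite{wz}. That is, we sample $X$ at stopping times, join the sampled values by straight lines, solve the resulting ordinary differential equation, and let the mesh tend to zero.

Williams \cite{wil} solved \eqref{e.1} path-wise when $X$ is a L\'evy process. His method has two steps. One first constructs the L\'evy area. One then shows that the path and the area have finite $p$- and $(p/2)$-variation, so that the theory of Lyons \cite{ly94,ly98} applies. L\'evy processes were studied further by Friz and Shekhar \cite{fs}. The same two steps were carried out for all semi-martingales by Chevyrev and Friz \cite{cf}, who recovered the Wong--Zakai theorem of Kurtz, Pardoux and Protter \cite{kpp}, and for rough semi-martingales by Friz and Zorin-Kranich \cite{fzk}.

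The first step cannot be avoided, because the area itself solves an equation of the form \eqref{e.1}. Our main result, Theorem \ref{t.main}, is that nothing else is needed:
\begin{quote}\em
If the polygonal areas of an adapted c\`adl\`ag process converge in probability along all sequences of stopping time partitions with vanishing mesh, then so do the polygonal approximations of every smooth equation. The limits are path-wise functions of the process and its area.
\end{quote}
The Bichteler--Dellacherie theorem \cite{pro} identifies the processes against which all bounded predictable processes can be integrated. Theorem \ref{t.main} answers the corresponding question for differential equations. The resulting class contains the semi-martingales, the continuous paths of finite $p$-variation with $p<2$ treated in \cite{ly94}, and the arbitrary one-dimensional signals of Doss \cite{dos} and Sussmann \cite{sus}. It also contains planar paths which have infinite $p$-variation for every $p$, in every direction and on every interval.

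It matters that the approximations are inscribed polygons. For general smooth approximations, convergence of the path and the area does not determine the limit of the solutions; see Friz and Oberhauser \cite{fo}. The closest earlier results that I know all assume some variation bound. Yang \cite{yang} studies the Riemann--Stieltjes area of paths with vanishing $2$-variation as a means of lifting them to rough paths. Property (RIE) of Perkowski and Pr\"omel \cite{pp}, which gives convergence of the Euler scheme \cite{aklp}, asks for convergent Riemann sums together with a uniform $p$-variation control. Gyurk\'o \cite{gy} allows a different finite exponent for each coordinate. Antonelli and Young \cite{ay} give a criterion for a $\frac12$-H\"older curve to have an area in exactly the sense of Corollary \ref{c.det} below.

The proof has a deterministic half and a probabilistic half. If the area varies little, then a path which oscillates many times must do so along a line which turns slowly. We remove such oscillations by a Doss--Sussmann transformation along the moving line, inside a discrete argument in the style of Davie \cite{dav}. In the probabilistic half we use the choice of whether or not to sample $X$ at a given time as a bet on its next increment. Bounded areas mean bounded winnings. This is enough to run martingale estimates, provided that they are made in a quadratic form fitted to the shape of the path.

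We treat only geometric solutions in the sense of \cite{wil}, which are the canonical solutions of Marcus \cite{mar}. The correction which turns them into forward solutions needs square-summable jumps, and our processes need not have these.

The first section solves \eqref{e.1} for deterministic paths. The second section proves the characterisation and gives examples. Its main estimate is proved in the third section. The appendix contains the Lipschitz bound for the flows.

\section{Discontinuous paths - no condition on $p$}\label{s.det}

For $u,v\in\R^d$ let $u\wedge v=(u^iv^j-u^jv^i)_{i<j}$, with the Euclidean norm. If $P$ and $P'$ are the orthogonal projections onto the lines spanned by $u$ and $v$, then $\|P-P'\|=|u\wedge v|/(|u||v|)$. We write $P^\perp=\mathrm{Id}-P$ and $x_{s,t}=x_t-x_s$.

\begin{defn}
Let $D$ be $[0,T]$ or a finite set of times. An \emph{enhanced path} on $D$ is a map $x:D\to\R^d$ together with areas $A_{s,t}$ satisfying
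\begin{equation}\label{e.chen}
A_{s,t}=A_{s,u}+A_{u,t}+\half\,x_{s,u}\wedge x_{u,t},\qquad s\le u\le t.
\end{equation}
It is \emph{c\`adl\`ag} if $x$ and $A_{0,\cdot}$ are. It is a \emph{polygon} if $D$ is finite and $A_{s,t}=0$ for consecutive $s,t$.
\end{defn}

Intervals are always intervals of $D$. For $I=[s,t]$ we write $x_I$ and $A_I$ for $x_{s,t}$ and $A_{s,t}$. An \emph{increment in $I$} is a vector $x_{u,v}$ with $u,v\in I$. Put
\begin{gather*}
m(I)=\sup_{J\subset I}|A_J|,\qquad \|I\|=\max\big(\diam x(I),\,m(I)^{1/2}\big),\\
h(I)=\sup\{|a\wedge b|:\ a,b\text{ increments in }I\}.
\end{gather*}
We call $\|I\|$ the \emph{size} of $I$, and we also write $m(s,t)$ and $h(s,t)$. By \eqref{e.chen} a triangle with vertices in $x(I)$ has area at most $3m(I)$, so
\begin{equation}\label{e.hm}
h(I)\le 12\,m(I).
\end{equation}

\begin{defn}
The \emph{variation of the area at scale $\eps$} is
$$
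V_I(\eps)=\sup\sum_j m(J_j),
$$
where the supremum is over finite families of non-overlapping intervals $J_j\subset I$ with $\|J_j\|>\eps$. For $\theta>0$ put
$$
N_\theta(x,A)=\|D\|+\sup_{\eps>0}\eps^\theta V_D(\eps).
$$
\end{defn}

\begin{rem}
If $p>2$ and $\|J\|>\eps$, then $m(J)\le\eps^{2-p}\|J\|^p$. So $N_{p-2}$ is finite when $x$ has finite $p$-variation and $A$ has finite $(p/2)$-variation. The converse fails, since $V_D=0$ for any path along a line with $A=0$.
\end{rem}

Let $f=(f_1,\dots,f_d)$ be vector fields on $\R^e$. For $0<\alpha\le1$, we say that $f\in\lip(k+\alpha)$ if $f$ and its first $k$ derivatives are bounded and the $k$th derivative is $\alpha$-H\"older. Put
$$
f_v=\sum_i v^if_i,\qquad F_b=\sum_{i<j}b^{ij}[f_i,f_j],\qquad [f_i,f_j]=Df_j\,f_i-Df_i\,f_j.
$$
Let $E_{s,t}$ be the time-one map of the vector field $f_{x_{s,t}}+F_{A_{s,t}}$. When $D$ is finite, let $\Phi^D_{s,t}$ be the composition of the maps $E$ over the consecutive steps from $s$ to $t$. For a polygon this is the flow of the ordinary differential equation which the polygon drives.

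\begin{defn}
Let $(x,A)$ be an enhanced path on $[0,T]$. A \emph{geometric solution} of $dy=f(y)\,dx$ is a c\`adl\`ag path $y$ such that
$$
\sum_{[s,t]\in\pi}|y_t-E_{s,t}(y_s)|\to0
$$
as the mesh of the partition $\pi$ tends to zero.
\end{defn}

This is a form of Davie's definition \cite{dav}. In this section we prove the following theorem.

\begin{thm}\label{t.det}
Let $0<\theta<\alpha\le1$ and $f\in\lip(2+\alpha)$. Let $(x,A)$ be a c\`adl\`ag enhanced path on $[0,T]$ with $N_\theta(x,A)<\infty$.
\begin{enumerate}
\item For each $y_0$ there is a unique geometric solution $y_t=\Phi_t(y_0)$. Its jumps are given by $y_t=E_{t-,t}(y_{t-})$. Each $\Phi_t$ is a bi-Lipschitz homeomorphism of $\R^e$.
\item Let $(x^n,A^n)$ be enhanced paths on partitions $\pi_n$ whose mesh tends to zero. Suppose that $\sup_nN_\theta(x^n,A^n)<\infty$ and
$$
\max_{s\le t\text{ in }\pi_n}\big(|x^n_{s,t}-x_{s,t}|+|A^n_{s,t}-A_{s,t}|\big)\to0.
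$$
Then their flows $\Phi^n$ satisfy $\max_{t\in\pi_n}\|\Phi^n_{0,t}-\Phi_t\|_\infty\to0$.
\end{enumerate}
\end{thm}

\subsection{Oscillation along a moving line.}

In this subsection $D$ is finite.

\begin{defn}\label{d.sub}
The \emph{$\eps$-subdivision} of $I=[s,t]$ starts at $\tau_0=s$. The time $\tau_{k+1}$ is the first $u>\tau_k$ in $I$ with $|x_{\tau_k,u}|>\eps$ or $m(\tau_k,u)>\eps^2$, and is $t$ if there is none. Let $n$ be the first index with $\tau_n=t$. With $\tau_k=s$ for $k<0$ and $\tau_k=t$ for $k>n$, put
$$
\Pi_k=[\tau_{k-2},\tau_k],\qquad 1\le k\le n+1.
$$
\end{defn}

Each $[\tau_{k-1},\tau_k)$ has size at most $2\eps$. For $1\le k<n$ the closed interval $[\tau_{k-1},\tau_k]$ has size greater than $\eps$.

\begin{lem}\label{l.dir}
Given $\eps>0$, one can attach to each interval $J$ of size greater than $\eps$ an orthogonal projection $P_J$ of rank one, with the following property. If $J,J'\subset K$ and $v$ is an increment in $K$ with $|v|\le4\eps$, then
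$$
\eps|P_J^\perp v|+\eps^2\|P_J-P_{J'}\|\le 24\,m(K).
$$
\end{lem}

\begin{proof}
Project onto an increment in $J$ of length greater than $\eps$ if there is one, and onto any line otherwise. If $m(K)>\eps^2$ the bound is trivial. If not, both lines come from increments $u,u'$ of length greater than $\eps$. The two terms are then at most $|u\wedge v|$ and $|u\wedge u'|$, and \eqref{e.hm} applies.
\end{proof}

The a priori estimate needs one derivative less than Theorem \ref{t.det}. Let $g\in\lip(1+\alpha)$. Form $G_b$ from $g$ as $F_b$ was formed from $f$, and let $\varphi_v$ be the time-one map of $g_v$. Let $(y_t)_{t\in D}$ be a sequence such that, for consecutive $s<t$, some solution of $\dot z=g_{x_{s,t}}(z)+G_{A_{s,t}}(z)$ goes from $y_s$ to $y_t$ in unit time. For $I=[s,t]$ put
$$
R_I=y_t-\varphi_{x_I}(y_s)-G_{A_I}(y_s).
$$
Constants in this subsection depend on the dimensions, on $\alpha$, on the norm of $g$ and on an upper bound for $\|D\|$. They do not depend on the number of points of $D$.

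On a single step $I$, Gronwall's lemma gives $|z_r-\varphi_{rx_I}(y_s)|\le C|A_I|$ for $0\le r\le1$. Inserting this in the equation gives
\begin{equation}\label{e.step}
|R_I|\le C\|I\|^\alpha|A_I|.
\end{equation}
In the next lemma, motion along the chosen lines costs nothing, however long it is.

\begin{lem}\label{l.move}
Let $\|I\|\le\eps\le\|D\|$. Cut $I$ into consecutive intervals $I_i=[t_{i-1},t_i]$, $1\le i\le n$, and let $P_1,\dots,P_n$ be orthogonal projections of rank one. Then
\begin{align*}
|R_I|\le{}&(1+C\eps)\sum_i|R_{I_i}|+C\eps^\alpha\Big(|A_I|+\eps|P_1^\perp x_I|\Big)\\
&+C\eps^\alpha\Big(\sum_i\big(|A_{I_i}|+\eps|P_i^\perp x_{I_i}|\big)+\eps^2\sum_{i<n}\|P_{i+1}-P_i\|\Big).
\end{align*}
\end{lem}

\begin{proof}
For a triple $u=(u_1,u_2,u_3)$ of vectors of length $O(\eps)$, with sum $v$, put
$$
z(u,y)=\varphi_{u_3}\varphi_{u_2}\varphi_{u_1}(y),\qquad a(u)=\half\sum_{i<j}u_i\wedge u_j.
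$$
Thus $z$ is the value at time $3$ of the solution of $\dot z_r=g_{u(r)}(z_r)$, where $u(r)=u_i$ on $[i-1,i)$. Its derivative in $u$ in the direction $k$ is $\int_0^3J_r\,g_{k(r)}(z_r)\,dr$, where $J_r$ is the Jacobian of the flow from time $r$ to time $3$. Expanding $J_r$ and $g(z_r)$ to first order about $y$ leaves remainders $O(\eps^{1+\alpha})$. So $D_uz$ is within $O(\eps^{1+\alpha})$ of the derivative of the Taylor polynomial
$$
y+g_v(y)+\half Dg_v(y)g_v(y)+G_{a(u)}(y).
$$
Consequently, if $u$ and $u'$ have the same sum,
\begin{equation}\label{e.taylor}
|z(u,y)-z(u',y)-G_{a(u)-a(u')}(y)|\le C\eps^{1+\alpha}|u-u'|.
\end{equation}
In particular $|z(u,y)-z(u',y)|\le C\eps|u-u'|$.

Mollify $G$ at scale $\eps$, so that $|G^\eps_b-G_b|\le C\eps^\alpha|b|$ and $|DG^\eps_b|\le C\eps^{\alpha-1}|b|$. For $b=O(\eps^2)$ define
$$
\Psi(u,b;y)=z(u,y)+G^\eps_{b-a(u)}\big(z(u,y)\big).
$$
This map has three properties, the last by \eqref{e.taylor}:
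\begin{itemize}
\item[(a)] $|D_y\Psi-\mathrm{Id}|\le C\eps$;
\item[(b)] $|\Psi(u,b+c;y)-\Psi(u,b;y)-G_c(y')|\le C\eps^\alpha|c|$ if $y'-y=O(\eps)$;
\item[(c)] $|\Psi(u,b;y)-\Psi(u',b;y)|\le C\eps^{1+\alpha}|u-u'|$ if $u$ and $u'$ have the same sum.
\end{itemize}

Write $y_i=y_{t_i}$, $v_i=x_{t_i,t_n}$ and $b_i=A_{t_i,t_n}$, and put
$$
\psi_i(P)=\Psi\big((0,Pv_i,P^\perp v_i),b_i;y_i\big).
$$
Fix $i\ge1$ and let $P=P_i$, $\Delta=x_{I_i}$ and $w=\varphi_\Delta(y_{i-1})$. Since $P\Delta$ and $Pv_i$ are collinear, their flows compose exactly. Using this, then (c), then \eqref{e.chen}, we get
\begin{align*}
\psi_{i-1}(P)&=\Psi\big((P\Delta,Pv_i,P^\perp v_{i-1}),b_{i-1};y_{i-1}\big)\\
&=\Psi\big((\Delta,Pv_i,P^\perp v_i),b_{i-1};y_{i-1}\big)+O(\eps^{1+\alpha}|P^\perp\Delta|)\\
&=\Psi\big((0,Pv_i,P^\perp v_i),b_i+A_{I_i};w\big)+O(\eps^{1+\alpha}|P^\perp\Delta|).
\end{align*}
Now $y_i=w+G_{A_{I_i}}(y_{i-1})+R_{I_i}$. So (a) and (b) give
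$$
|\psi_i(P_i)-\psi_{i-1}(P_i)|\le(1+C\eps)|R_{I_i}|+C\eps^\alpha\big(|A_{I_i}|+\eps|P_i^\perp x_{I_i}|\big).
$$
By (c), $|\psi_i(P_{i+1})-\psi_i(P_i)|\le C\eps^{2+\alpha}\|P_{i+1}-P_i\|$. At the two ends we have $\psi_n(P_n)=y_n$ and, comparing with the triple $(0,x_I,0)$,
$$
|\psi_0(P_1)-\varphi_{x_I}(y_0)-G_{A_I}(y_0)|\le C\eps^\alpha\big(|A_I|+\eps|P_1^\perp x_I|\big).
$$
Adding these estimates proves the lemma.
\end{proof}

\begin{propn}\label{p.apriori}
For every interval $I$,
$$
|R_I|\le C\omega(I),\qquad\text{where}\quad\omega(I)=\int_0^\infty\eps^{\alpha-1}V_I(\eps)\,d\eps.
$$
\end{propn}

\begin{proof}
Let $\|K\|\le\eps\le\|D\|$. We claim that there are non-overlapping intervals $K'\subset K$ of size at most $\eps/2$ such that
\begin{equation}\label{e.rec}
|R_K|\le(1+C\eps)\sum|R_{K'}|+C\eps^\alpha V_K(\eps/4).
\end{equation}
We may assume that $\|K\|>\eps/2$. Take the $(\eps/4)$-subdivision of $K$. Then $\Pi_1,\dots,\Pi_n$ all have size greater than $\eps/4$. Split each $[\tau_{k-1},\tau_k]$ into $K'=[\tau_{k-1},\tau_k)$ and its last step. Apply Lemma \ref{l.move}, using on both parts the projection $P_{\Pi_k}$ of Lemma \ref{l.dir} at scale $\eps/4$. Estimate the last steps by \eqref{e.step}. The error terms add up to at most
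$$
C\eps^\alpha\Big(m(K)+\sum_{k=1}^nm(\Pi_k\cup\Pi_{k+1})\Big).
$$
The intervals in this sum form three non-overlapping families, so \eqref{e.rec} follows.

Iterate \eqref{e.rec} with $\eps_j=2^{-j}\|I\|$. The function $V_K(\eps)$ is super-additive in $K$, and $\prod(1+C\eps_j)$ converges. As $D$ is finite, the intervals eventually have size zero, and then $R=0$. Hence $|R_I|\le C\sum_j\eps_j^\alpha V_I(\eps_j/4)\le C\omega(I)$.
\end{proof}

\subsection{Geometric solutions.}

We need the following bound, which is deduced from Proposition \ref{p.apriori} in Appendix \ref{app.hom}.

\begin{propn}\label{p.lip}
Let $D$ be finite, $0<\theta<\alpha\le1$ and $f\in\lip(2+\alpha)$. The maps $\Phi^D_{s,t}$ and their inverses are Lipschitz, with a constant which depends only on $f$, $\alpha$, $\theta$ and an upper bound for $N_\theta(x,A)$.
\end{propn}

\begin{proof}[Proof of Theorem \ref{t.det}]
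First let $D$ be finite and $I=[s,t]$. Apply Proposition \ref{p.apriori} with $g=f$, and apply \eqref{e.step} on the two-point set $\{s,t\}$. Since $\|I\|^\alpha m(I)\le\omega(I)$, we obtain
\begin{equation}\label{e.loc}
\|\Phi^D_{s,t}-E_{s,t}\|_\infty\le C\omega(I).
\end{equation}
For non-overlapping intervals of size at most $\delta$,
\begin{equation}\label{e.sum}
\sum\omega(I)\le\int_0^\delta\eps^{\alpha-1}V_D(\eps)\,d\eps\le C\delta^{\alpha-\theta}.
\end{equation}
Replace $\Phi^D$ by $E$ on each of these intervals in turn, from left to right. By Proposition \ref{p.lip} the whole composition changes by at most $C\delta^{\alpha-\theta}$.

Now let $(x,A)$ be the path in the theorem. As it is c\`adl\`ag, there are $0=r_0<\dots<r_L=T$ such that each $[r_{l-1},r_l)$ has size at most $\delta/2$. If $r_l$ is the last of these times with $r_l\le t$, put
$$
\Phi^\delta_t=E_{r_l,t}\circ E_{r_l-,r_l}\circ E_{r_{l-1},r_l-}\circ\dots\circ E_{r_1-,r_1}\circ E_{r_0,r_1-}.
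$$
Take a sequence as in part 2. For large $n$, the intervals $\pi_n\cap[r_{l-1},r_l)$ are non-empty and have size at most $\delta$ for $(x^n,A^n)$. They are separated by single steps. Make the above replacement on their intersections with $[0,t]$. This leaves at most $2L+1$ factors, each uniformly close to the corresponding factor of $\Phi^\delta_t$. Therefore
\begin{equation}\label{e.cauchy}
\limsup_n\,\max_{t\in\pi_n}\|\Phi^n_{0,t}-\Phi^\delta_t\|_\infty\le C\delta^{\alpha-\theta}.
\end{equation}
Restriction does not increase $N_\theta$. So \eqref{e.cauchy} applies to the restrictions of $(x,A)$ to partitions containing any given $t$. It follows that $\Phi^\delta_t$ converges as $\delta\to0$, uniformly in time and space, to a limit $\Phi_t$ which does not depend on the choice of the $r_l$. Then \eqref{e.cauchy} proves part 2.

The limit is c\`adl\`ag. Including $t$ among the $r_l$ gives $\Phi_t=E_{t-,t}\circ\Phi_{t-}$. By Proposition \ref{p.lip} the inverses of the approximating maps also converge uniformly, so $\Phi_t$ is a bi-Lipschitz homeomorphism.

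Let $y_t=\Phi_t(y_0)$. Passing to the limit in \eqref{e.loc} gives $|y_t-E_{s,t}(y_s)|\le C\omega([s,t])$. In a partition $\pi$, the intervals for which $(s,t]$ contains no $r_l$ contribute at most $C\delta^{\alpha-\theta}$, as in \eqref{e.sum}. There are at most $L$ others, and by the jump formula their contributions vanish with the mesh. So $y$ is a geometric solution. If $y'$ is another with $y'_0=y_0$, and $t\in\pi$, then Proposition \ref{p.lip} gives
$$
|y'_t-\Phi^\pi_{0,t}(y_0)|\le C\sum_{[u,v]\in\pi}|y'_v-E_{u,v}(y'_u)|\to0.
$$
Hence $y'=y$.
\end{proof}

\section{Discontinuous processes - the area criterion}\label{s.main}

Let $X$ be an adapted c\`adl\`ag process in $\R^d$, on a filtered probability space satisfying the usual conditions. A \emph{random partition} $\pi$ is a finite sequence of stopping times $0=\tau_0\le\dots\le\tau_N=T$. A sequence of random partitions is \emph{fine} if the mesh tends to zero in probability. Let $X^\pi$ be the polygon with vertices $X_{\tau_k}$. Its area is
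$$
a^\pi=\half\sum_kX_{0,\tau_k}\wedge X_{\tau_k,\tau_{k+1}}.
$$
Let $Y^\pi_t$, $t\in\pi$, be the solution of the ordinary differential equation $dY=f(Y)\,dX^\pi$, started at a point $Y_0\in\R^e$.

\begin{thm}\label{t.main}
The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ has an area: $a^{\pi_n}$ converges in probability for every fine sequence $(\pi_n)$.
\item[(ii)] $Y^{\pi_n}_T$ converges in probability for every fine sequence, every $e$, every $f\in C_b^\infty$ and every $Y_0$.
\item[(iii)] There is an adapted c\`adl\`ag enhancement $(X,A)$ such that, almost surely, $A_{t-,t}=0$ for all $t$ and $N_\theta(X,A)<\infty$ for all $\theta>0$. On this one event, for every $\gamma>2$, every $f\in\lip(\gamma)$ and every $Y_0$, equation \eqref{e.1} has a unique geometric solution $Y$, and the maps $Y_0\mapsto Y_t$ are bi-Lipschitz homeomorphisms. For each such $f$ and every fine sequence,
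$$
\sup_{Y_0}\,\max_{t\in\pi_n}|Y^{\pi_n}_t-Y_t|\to0\qquad\text{in probability.}
$$
\end{enumerate}
\end{thm}

Since $A_{t-,t}=0$, the solution crosses a jump by following $f_{\Delta X_t}$ for unit time, as in \cite{mar,wil}. The theorem rests on the following estimate.

\begin{thm}\label{t.var}
Suppose that the areas $a^\pi$, over all random partitions $\pi$, are bounded in probability. Then for every $\theta>0$ the variables $N_\theta(X^\pi)$ are bounded in probability.
\end{thm}

We prove it in Section \ref{s.proofs}.

\begin{proof}[Proof of Theorem \ref{t.main}]
Clearly (iii) implies (ii). Assume (ii), and take $f_v(y,b)=(v,\half\chi(y)\,y\wedge v)$ and $Y_0=0$, where $\chi$ is a smooth cut-off equal to one on a large ball about the origin. On the event that $X_{0,t}$ stays in the ball, the second component of $Y^\pi_T$ is $a^\pi$. This gives (i). It remains to show that (i) implies (iii).

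\emph{Boundedness.} Two fine sequences can be interlaced, so all have the same limit $a_T$. Hence, given $\delta>0$, there is $\eta>0$ such that $\PP(|a^\pi-a_T|>1)<\delta$ whenever $\pi$ has mesh at most $\eta$. Any $\pi$ acquires such a mesh when we add a fixed finite grid. Each added point changes $a^\pi$ by at most $(\diam X[0,T])^2$. So Theorem \ref{t.var} applies.

\emph{The area process.} Let $a^\pi_t$ be the area $a^\pi$ computed for $X$ stopped at $t$. This is an adapted c\`adl\`ag process. Let $(\pi_n)$ and $(\pi'_n)$ be fine and let $\eta>0$. Let $\sigma_n$ be the infimum of the times at which $|a^{\pi_n}_t-a^{\pi'_n}_t|>\eta$, or $T$ if there are none. Form two random partitions. They follow $\pi_n$ and $\pi_n'$ respectively before $\sigma_n$, both contain $\sigma_n$, and both follow $\pi_n$ afterwards. They are fine, and their areas differ by $a^{\pi_n}_{\sigma_n}-a^{\pi'_n}_{\sigma_n}$. By (i) and right-continuity,
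$$
\PP\Big(\sup_t|a^{\pi_n}_t-a^{\pi'_n}_t|>\eta\Big)\to0.
$$
So along every fine sequence $a^{\pi_n}_t$ converges, uniformly in probability, to one adapted c\`adl\`ag process $a_t$. Put
$$
A_{s,t}=a_t-a_s-\half X_{0,s}\wedge X_{s,t}.
$$
This satisfies \eqref{e.chen}. The same formula with $a^\pi$ in place of $a$ gives the areas of the polygon $X^\pi$.

Choose deterministic partitions $\pi_n$, with vanishing mesh, along which the convergence is almost surely uniform. The jump of $a^{\pi_n}$ at $t$ is $\half X_{0,\tau}\wedge\Delta X_t$, where $\tau$ is the last point of $\pi_n$ strictly before $t$. In the limit this gives $A_{t-,t}=0$. Next, move each time to the first point of $\pi_n$ not before it. This keeps intervals non-overlapping, and right-continuity shows that
$$
N_\theta(X,A)\le\liminf_nN_\theta(X^{\pi_n}).
$$
By Theorem \ref{t.var} and Fatou's lemma the right side is almost surely finite. Taking $\theta=1,\frac12,\frac13,\dots$ gives a single event on which $N_\theta(X,A)<\infty$ for all $\theta>0$.

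\emph{The solutions.} Given $\gamma>2$, choose $0<\theta<\alpha=\min(\gamma-2,1)$. Part 1 of Theorem \ref{t.det} gives the solutions and the flow. Every subsequence of a fine sequence has a further subsequence along which the mesh and the area processes converge almost surely. Fix $K$. Part 2 of Theorem \ref{t.det} applies, path by path, along those $n$ for which $N_\theta(X^{\pi_n})\le K$. By Theorem \ref{t.var}, the probability that this inequality fails is small uniformly in $n$ when $K$ is large. This proves the convergence in (iii).
\end{proof}

On a probability space with one point we obtain a necessary and sufficient form of the theorem of \cite{ly94}.

\begin{cor}\label{c.det}
Let $x$ be any c\`adl\`ag path. The solutions driven by its inscribed polygons converge as the mesh tends to zero, for every $f\in C_b^\infty$, if and only if the signed areas of these polygons converge. They then converge for every $f\in\lip(\gamma)$, $\gamma>2$.
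\end{cor}

\begin{eg}
Condition (i) can be checked for one pair of coordinates at a time. It holds for a pair of semi-martingales, because $a^\pi$ is a Riemann sum for an It\^o integral \cite[Theorem II.21]{pro}. So that one classical fact yields the geometric solutions of \cite{wil} and \cite{cf}. For other pairs, take $X_0=0$ and write
\begin{equation}\label{e.trap}
2(a^\pi)^{12}=\sum_k\big(X^1_{\tau_k}+X^1_{\tau_{k+1}}\big)X^2_{\tau_k,\tau_{k+1}}-X^1_TX^2_T.
\end{equation}
By dominated convergence this converges if $X^2$ has bounded variation, whatever $X^1$ is. By Young's theorem \cite{you} it converges if $X^1$ is continuous and the two coordinates have finite $p$- and $q$-variation with $1/p+1/q>1$. For instance, $X$ may consist of time, a Cauchy process, and a fractional Brownian motion with any Hurst index $H>0$. The condition on $f$ remains $\gamma>2$, however small $H$ is.
\end{eg}

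\begin{eg}
Let $e_k$ be alternately the two basis vectors of $\R^2$. Let $w_k$ be a zigzag between $0$ and $\delta_k$, with $n_k$ equal teeth and $w_k(0)=0$. Put $x^k=\sum_{j\le k}w_je_j$. Take $\delta_0=1$, and choose $\delta_k\le\delta_{k-1}/10$ so that $\delta_k\,\mathrm{length}(x^{k-1})\le2^{-k}$. Then choose $n_k\ge\delta_k^{-k}$ so large that $x^{k-1}$ moves by less than $\delta_k/k$ during one tooth.

By \eqref{e.trap}, passing from $x^{k-1}$ to $x^k$ changes $a^\pi$ by at most $2^{1-k}$, uniformly in $\pi$. So the continuous path $x=\lim x^k$ has an area, and Corollary \ref{c.det} applies to it. Yet on any interval, and for infinitely many $k$, a non-zero linear functional of $x$ makes of order $n_k$ oscillations of order $\delta_k$. Its $p$-variation is therefore infinite for every $p$.
\end{eg}

\begin{rem}
Convergence along all stopping times is a real restriction. Let $X$ be a planar fractional Brownian motion with $H<\frac12$, and use the uniform partition with $n$ steps. By the ergodic theorem, a fixed proportion of the double steps enclose an area of order $n^{-2H}$. So $N_\theta(X^\pi)$ is at least of order $n^{1-2H-\theta H}$. By Theorem \ref{t.var} the areas along stopping times are unbounded, although for $H>\frac14$ they converge along the dyadic partitions \cite{cq}. Theorem \ref{t.main} makes no claim about convergence along one special sequence of partitions.
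\end{rem}

\section{Proof of Theorem \ref{t.var}}\label{s.proofs}

We work in discrete time, with constants which do not depend on the number of steps. Let $Z_0,\dots,Z_N$ be adapted to $\F_0\subset\dots\subset\F_N$, and regard $Z$ as a polygon. A \emph{stopping partition} is a random set $\rho\subset\{0,\dots,N\}$ which contains $0$ and $N$ and satisfies $\{n\in\rho\}\in\F_n$. We write $I\in\rho$ for its intervals. Put
$$
\Lambda(\rho)=\sum_{I\in\rho}A_I,\qquad \Gamma=\sup_\rho\E|\Lambda(\rho)|.
$$
Thus $\Lambda(\rho)$ is the area of $Z$ minus the area of the polygon through the points $Z_n$, $n\in\rho$.

Until the last subsection we assume that $\|[0,N]\|\le1$. Then all the quantities below are bounded. The letter $C$ denotes a constant depending only on $d$; any further dependence is shown by a subscript. Our aim is the following bound on $V=V_{[0,N]}$.

\begin{propn}\label{p.exp}
For every $\theta>0$ and $\eps>0$ we have $\E V(\eps)\le C_\theta(1+\Gamma)\,\eps^{-\theta}$.
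\end{propn}

The distance $\|P-P'\|$ between lines is a multiple of the Hilbert--Schmidt distance. It therefore satisfies the triangle inequality and Ptolemy's inequality. These read
\begin{align}
|a\wedge b|\,|v|&\le|a\wedge v|\,|b|+|b\wedge v|\,|a|,\label{e.tri}\\
|a\wedge b|\,|u\wedge v|&\le|a\wedge u|\,|b\wedge v|+|a\wedge v|\,|b\wedge u|.\label{e.ptol}
\end{align}
For an interval $K$ define the semi-norm
$$
|v|_K=\max\{|a\wedge v|:\ a\text{ an increment in }K\}.
$$
By \eqref{e.tri},
\begin{equation}\label{e.width}
h(K)\,|v|\le2\diam Z(K)\,|v|_K.
\end{equation}

\subsection{Betting with areas.}

The first lemma is our substitute for the martingale property.

\begin{lem}\label{l.bet}
Let $\tau_0<\tau_1<\cdots$ be the points of a stopping partition, with $\tau_k=0$ for $k<0$ and $\tau_k=N$ after the last point. Let $L\ge1$. Let $\xi_k$ be $\F_{\tau_k}$-measurable linear forms such that $|\xi_k(v)|\le|v|_{[\tau_{k-L},\tau_k]}$ for all $v$. Then
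$$
\Big|\E\sum_k\xi_k(Z_{\tau_k,\tau_{k+1}})\Big|\le CL\Gamma.
$$
\end{lem}

\begin{proof}
Let $b_k=\E[Z_{\tau_k,\tau_{k+1}}\mid\F_{\tau_k}]$. Restrict $k$ to one residue class modulo $L+1$, so that the windows $[\tau_{k-L},\tau_{k+1}]$ do not overlap. It is enough to show that
\begin{equation}\label{e.drift}
\E\sum_k|b_k|_{[\tau_{k-L},\tau_k]}\le C\Gamma.
\end{equation}
In a given window write $s=\tau_{k-L}$ and $t=\tau_k$. A \emph{bookmark} is an adapted sequence of times $\beta_n$, $s\le n\le t$, with $\beta_s=s$ and $\beta_n\in\{\beta_{n-1},n\}$. We claim that for any choice of one bookmark in each window,
\begin{equation}\label{e.book}
\E\sum_k|Z_{\beta_t,t}\wedge b_k|\le C\Gamma.
\end{equation}
Let $\rho'$ consist of $0$, $N$, the ends of the windows, and the times $n$ with $\beta_n=n$. Fix a coordinate and a sign. Let $\rho''$ be $\rho'$ with $t$ added whenever that coordinate of $Z_{\beta_t,t}\wedge b_k$ has that sign. Both are stopping partitions. By \eqref{e.chen}, $\Lambda(\rho')-\Lambda(\rho'')$ is the sum of $\half Z_{\beta_t,t}\wedge Z_{t,\tau_{k+1}}$ over the added points. Taking expectations, and summing over coordinates and signs, gives \eqref{e.book}.

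It remains to recover the semi-norm from a bounded number of bookmarks. We use the doubling rule from Chan's streaming algorithm for enclosing cylinders \cite{chan}. Put $z_n=Z_{s,n}$ and $r_s=0$. Let $r_n=z_n$ if $|z_n|>2|r_{n-1}|$, and $r_n=r_{n-1}$ otherwise. Put
$$
w_n=\frac{|r_{n-1}\wedge z_n|}{\max(|r_{n-1}|,|z_n|)},\qquad\text{with }0/0=0.
$$
At time $n>s$, let $j\le n$ be the first index which maximises $w_j$. Store the times at which $r_n$, $r_{j-1}$ and $z_j$ were observed. Each stored time is $n$ or was already stored at time $n-1$. So three bookmarks can carry them.

Take $j$ as at time $t$, and let $w=w_j$. Let $n\le t$ with $z_n\ne0$. Then $|z_n|\le2|r_n|$, and $z_n$ is within $2w$ of the line $\R r_n$. If $r'$ and $r''$ are successive non-zero values of $r$, their lines are at distance at most $w/|r'|$. As the lengths double, the lines of $r_n$ and $r_t$ are at distance at most $2w/|r_n|$. Hence $z_n$ is within $6w$ of $\R r_t$. By \eqref{e.tri},
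$$
|z_n\wedge b|\le2|r_t\wedge b|+6w|b|\le2|r_t\wedge b|+6|r_{j-1}\wedge b|+6|z_j\wedge b|
$$
for every $b$. Now \eqref{e.book}, applied to our three bookmarks and to the constant bookmark $s$, gives \eqref{e.drift}.
\end{proof}

Below we cut each interval of a stopping partition by rules which do not anticipate. All the cuts together form a new stopping partition, and Lemma \ref{l.bet} is applied to that partition. Where no form $\xi_k$ is specified, it is zero.

\subsection{Triangles and areas.}

For $I=[s,t]$ and $0<\mu\le\half$, let $H_\mu(I)$ be the largest value of $\sum h(J)$ over families of non-overlapping intervals $J=[u,v]\subset I$ with $h(J)\ge\mu\,h(s,v)$.

\begin{lem}\label{l.fat}
For every stopping partition $\rho$,
$$
\E\sum_{I\in\rho}H_\mu(I)\le C\log(1/\mu)\,\E\sum_{I\in\rho}h(I)+C_\mu\Gamma.
$$
\end{lem}

\begin{proof}
In $I=[s,t]$, let $e_1$ be the first time at which $h(s,\cdot)>0$. Let $e_{j+1}$ be the first time at which $h(s,\cdot)>2h(s,e_j)$. These times are capped at $t$. Call $[e,e')=[e_j,e_{j+1})$ an \emph{epoch} if $e_j<t$. Summing a geometric series gives
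\begin{equation}\label{e.epoch}
\sum_{\text{epochs}}h(s,e')\le3h(I).
\end{equation}
Take a family as in the definition of $H_\mu(I)$, with every $h(J)>0$. At most one $J$ ends at $t$. For each epoch, at most one $J$ ends in it and starts before it. These intervals contribute at most $4h(I)$. Each of the others lies in an epoch and satisfies $\mu\ell\le h(J)\le2\ell$, where $\ell=h(s,e)$.

Let $n(\lambda)$ be the largest number of non-overlapping intervals in the epoch with $h>\lambda\ell$. The epoch contributes at most $\sum_\lambda2\lambda\ell\,n(\lambda)$, where $\lambda$ runs over the powers of two in $[\mu/2,1]$. So it suffices to prove, for each such $\lambda$, that
\begin{equation}\label{e.count}
\E\sum_{I\in\rho}\ \sum_{\text{epochs}}\lambda\ell\,n(\lambda)\le C\,\E\sum_{I\in\rho}h(I)+C\lambda^{-1}\Gamma.
\end{equation}

At time $e$ choose increments $a,b$ in $[s,e]$ with $|a\wedge b|=\ell$. Define the quadratic form
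$$
Q(v)=\big(|a\wedge v|^2+|b\wedge v|^2\big)/\ell,
$$
and write $Q(\cdot,\cdot)$ for its bilinear form. By \eqref{e.ptol}, $|u\wedge v|^2\le Q(u)Q(v)$. Also $Q(v)\le8\ell$ for every increment $v$ in the epoch.

Let $\tau_0=e$. Let $\tau_{k+1}$ be the first $u>\tau_k$ at which both $h(\tau_k,u)>\lambda\ell$ and $Q(Z_{\tau_k,u})>\lambda\ell/4$, capped at $e'$. Let $n$ be the last index with $\tau_n<e'$. An interval with $h>\lambda\ell$ has an increment with $Q>\lambda\ell$. So it contains a time $u$ with $Q(Z_{\tau_k,u})>\lambda\ell/4$. It follows that $[\tau_k,\tau_{k+1})$ cannot contain two non-overlapping intervals of this kind. Hence $n(\lambda)\le2n+1$.

For $1\le k\le n$ put $\Delta_k=Z_{\tau_k,\tau_{k+1}}$ and $\xi_k(v)=Q(Z_{\tau_1,\tau_k},v)$. The Cauchy--Schwarz inequality gives
$$
|\xi_k(v)|\le4\max(|a\wedge v|,|b\wedge v|).
$$
In particular $|\xi_n(\Delta_n)|\le4h(s,e')$. For $n\ge1$ we therefore have
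\begin{align*}
(n-1)\frac{\lambda\ell}4\le\sum_{k=1}^{n-1}Q(\Delta_k)&=Q(Z_{\tau_1,\tau_n})-2\sum_{k=1}^{n-1}\xi_k(\Delta_k)\\
&\le16\,h(s,e')-2\sum_{k=1}^n\xi_k(\Delta_k).
\end{align*}
So in all cases
$$
\lambda\ell\,n(\lambda)\le C\,h(s,e')-16\sum_{k=1}^n\xi_k(\Delta_k).
$$
The interval $K=[\tau_{k-1},\tau_k]$ has increments $a',b'$ with $|a'\wedge b'|>\lambda\ell$. By \eqref{e.ptol},
$$
\lambda\ell\,|a\wedge v|\le|a'\wedge a|\,|b'\wedge v|+|a'\wedge v|\,|b'\wedge a|\le4\ell\,|v|_K,
$$
and the same holds for $b$. Thus $|\xi_k(v)|\le16\lambda^{-1}|v|_K$. Lemma \ref{l.bet} and \eqref{e.epoch} now give \eqref{e.count}.
\end{proof}

Path by path, the area can be far larger than every inscribed triangle. The next lemma reverses \eqref{e.hm} on average.

\begin{lem}\label{l.area}
There is a constant $B\ge1$, depending only on $d$, such that for every stopping partition $\rho$,
$$
\E\sum_{I\in\rho}m(I)\le B\,\E\sum_{I\in\rho}h(I)+C\Gamma.
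$$
\end{lem}

\begin{proof}
Let $\lambda>0$ be small. In $I=[s,t]$ put $\sigma_0=s$. Let $\sigma_{k+1}$ be the first $u>\sigma_k$ with $m(\sigma_k,u)\ge\lambda\,m(s,u)$, capped at $t$. This cuts $I$ into intervals $J_k=[\sigma_{k-1},\sigma_k]$, $1\le k\le n$. One step of a polygon changes an area by one triangle, so
\begin{equation}\label{e.J}
m(J_k)\le\lambda m(I)+h(I)\quad(k\le n),\qquad m(J_k)\ge\lambda m(s,\sigma_k)\quad(k<n).
\end{equation}
Put $\Sigma_I=\sum_km(J_k)$ and $S_I=\max_k|A_{J_1}+\dots+A_{J_k}|$.

Let $p$ be the last index in $\{0,\dots,n-1\}$ with $\lambda^2m(s,\sigma_p)\le h(s,\sigma_p)$. Then $m(s,\sigma_p)\le\lambda^{-2}h(I)$. For $p<k<n$,
$$
A_{s,\sigma_k}=A_{s,\sigma_p}+\sum_{j=p+1}^k\big(A_{J_j}+\half Z_{s,\sigma_{j-1}}\wedge Z_{J_j}\big).
$$
The $j$th wedge product is at most $h(s,\sigma_j)\le\lambda^2m(s,\sigma_j)\le\lambda m(J_j)$. Times between the $\sigma_k$ are handled by \eqref{e.chen} and \eqref{e.J}. Since $m(I)\le2\max_u|A_{s,u}|+h(I)$, we obtain
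\begin{equation}\label{e.mI}
m(I)\le C\big(\lambda^{-2}h(I)+S_I+\lambda\Sigma_I+\lambda m(I)\big).
\end{equation}

Let $D_I=\sum_k\big|\E[A_{J_k}\mid\F_{\sigma_{k-1}}]\big|$. Fix a coordinate and a sign. Keep $J_k$ if that coordinate of its conditional expectation has that sign, and otherwise cut it into single steps. The result is a stopping partition. It follows that $\E\sum_ID_I\le C\Gamma$. Now apply the Doob decomposition and Davis' inequality \cite{davis} in each $I$:
$$
\E\sum_IS_I\le C\,\E\sum_I\Big(\sum_k|A_{J_k}|^2\Big)^{1/2}+C\Gamma.
$$
By \eqref{e.J} the square root is at most
$$
\big((\lambda m(I)+h(I))\Sigma_I\big)^{1/2}\le\lambda^{1/2}\Sigma_I+\lambda^{1/2}m(I)+\lambda^{-1/2}h(I).
$$
Insert this in \eqref{e.mI}. For all small $\lambda$ we get, with $C_1\ge1$ depending only on $d$,
\begin{equation}\label{e.contr}
\E\sum_Im(I)\le C_1\lambda^{-2}\,\E\sum_Ih(I)+C_1\lambda^{1/2}\,\E\sum_I\Sigma_I+C\Gamma.
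\end{equation}

Put $B=2C_1\lambda^{-2}$ and
$$
\kappa=\sup_\rho\,\E\sum_{I\in\rho}\big(m(I)-Bh(I)\big).
$$
This is finite because $N$ is finite, and the partition into single steps shows that $\kappa\ge0$. If $k<n$ and $Bh(J_k)>\half m(J_k)$, then \eqref{e.J} and \eqref{e.hm} give $h(J_k)\ge\mu h(s,\sigma_k)$ with $\mu=\lambda/(24B)$. Therefore
$$
B\sum_kh(J_k)\le\half\Sigma_I+Bh(I)+BH_\mu(I).
$$
Apply the definition of $\kappa$ to the partition formed by all the $J_k$, and then Lemma \ref{l.fat}:
$$
\E\sum_I\Sigma_I\le2\kappa+CB\log(1/\mu)\,\E\sum_Ih(I)+C_\lambda\Gamma.
$$
Since $\lambda^{1/2}\log(1/\mu)\to0$ as $\lambda\to0$, we can fix $\lambda$, depending only on $d$, so that \eqref{e.contr} becomes
$$
\E\sum_Im(I)\le B\,\E\sum_Ih(I)+\half\kappa+C\Gamma.
$$
Taking the supremum over $\rho$ gives $\kappa\le2C\Gamma$.
\end{proof}

\subsection{Passing from one scale to the next.}

With the notation of Definition \ref{d.sub} for the $\eps$-subdivision of $I$, put
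$$
W_\eps(I)=\sum_{k=1}^{n+1}m(\Pi_k).
$$

\begin{lem}\label{l.W}
Let $M\ge2$ be an integer. Let $\rho$ be a stopping partition such that $\diam Z[s,t)\le M\eps$ for each of its intervals $[s,t]$. Then
$$
\E\sum_{I\in\rho}W_\eps(I)\le C\log M\;\E\sum_{I\in\rho}h(I)+C_M\Gamma.
$$
\end{lem}

\begin{proof}
Write $\eta_k=h(\Pi_k)$. The $\Pi_k$ with $k$ even, over all $I$, form a stopping partition, and so do those with $k$ odd. By Lemma \ref{l.area},
\begin{equation}\label{e.Wh}
\E\sum_IW_\eps(I)\le B\,\E\sum_I\sum_k\eta_k+C\Gamma.
\end{equation}
Put $K=3M^2$ and $\mu=1/(9BM^4)$. In $I=[s,t]$, call $k$ \emph{thin} if $k<n$ and $\eta_k<\mu h(s,\tau_k)$. The other indices contribute at most $2h(I)+2H_\mu(I)$ to $\sum_k\eta_k$.

Write $\Delta_j=Z_{\tau_j,\tau_{j+1}}$. For thin $k$ put
$$
L_k=(M\eps)^{-2}\sum_{k\le j<\min(k+K,n)}\langle Z_{\tau_k,\tau_j},\Delta_j\rangle.
$$
Expanding the square of $Z_{\tau_k,\tau_{k'}}$, where $k'=\min(k+K,n-1)$, gives
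\begin{equation}\label{e.L}
-L_k\ge\frac1{2(M\eps)^2}\sum_{k\le j<k'}|\Delta_j|^2-\frac12-\frac{|\Delta_{n-1}|}{M\eps}\,\mathbf 1_{\{k+K\ge n\}}.
\end{equation}
We estimate $\eta_k(1+L_k)$ in three cases.

Suppose that $k+K<n$ and that all $K$ increments in \eqref{e.L} are longer than $\eps$. Then $1+L_k\le0$.

Suppose that $k+K<n$ and that one of them is not. Then the corresponding interval of the subdivision has $m>\eps^2$. There are at most $W_\eps(I)/\eps^2$ such intervals, and each serves at most $K$ values of $k$. Also $\eta_k\le\mu M^2\eps^2$ and $1+L_k\le\frac32$. So this case contributes at most $\frac32K\mu M^2W_\eps(I)=W_\eps(I)/(2B)$.

Finally, at most $K$ thin indices have $k+K\ge n$. For these, \eqref{e.width} gives
$$
\eta_k\frac{|\Delta_{n-1}|}{M\eps}\le2\mu\,|\Delta_{n-1}|_{[s,\tau_k]}\le2\mu\,h(I).
$$
So they contribute at most $4K\mu\,h(I)\le h(I)$.

Altogether,
$$
\sum_k\eta_k\le3h(I)+2H_\mu(I)+\frac{W_\eps(I)}{2B}-\sum_{k\text{ thin}}\eta_kL_k.
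$$
The last sum equals $\sum_{j<n}\xi_j(\Delta_j)$, where
$$
\xi_j(v)=(M\eps)^{-2}\sum_{\substack{k\text{ thin}\\ j-K<k\le j}}\eta_k\langle Z_{\tau_k,\tau_j},v\rangle.
$$
This form is $\F_{\tau_j}$-measurable. By \eqref{e.width}, $|\xi_j(v)|\le2K|v|_{[\tau_{j-K-1},\tau_j]}$. So by Lemma \ref{l.bet} the total of these sums over $I$ has expectation at most $C_M\Gamma$ in absolute value. Now use Lemma \ref{l.fat}, insert the result in \eqref{e.Wh}, and move the term in $W_\eps$ to the left.
\end{proof}

The intervals in the definition of $V$ may depend on the future. The following deterministic lemma reduces them to the subdivision, which does not.

\begin{lem}\label{l.needle}
Let $I=[s,t]$. Any non-overlapping intervals $J\subset[s,t)$ with $2\eps<\|J\|\le4\eps$ satisfy $\sum m(J)\le CW_\eps(I)$.
\end{lem}

\begin{proof}
Let $J=[u,v]$. As $\|J\|>2\eps$, the indices $k$ with $u<\tau_k\le v$ form a non-empty range $p\le k\le q$, with $q<n$. Different $J$ have disjoint ranges. So it suffices to show that $m(J)\le CS$, where $S=\sum_{k=p}^qm(\Pi_{k+1})$.

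Let $P_k$ be the projection which Lemma \ref{l.dir} attaches to $[\tau_{k-1},\tau_k]$. For $w\in J$ put $z_w=Z_{u,w}$ and
$$
g_k(w)=A_{u,w}-\half z_w\wedge P_kz_w,\qquad g'_k(w)=\eps P_k^\perp z_w.
$$
Both vanish at $u$. For $w<w'$ in $J\cap\Pi_{k+1}$ and $\delta=P_k^\perp Z_{w,w'}$, we have
$$
g_k(w')-g_k(w)=A_{w,w'}+\half z_w\wedge\delta-\half\delta\wedge P_kz_{w'}.
$$
By Lemma \ref{l.dir}, $g_k$ and $g'_k$ vary by at most $Cm(\Pi_{k+1})$ on $J\cap\Pi_{k+1}$. For $k<q$ they also change by at most $Cm(\Pi_{k+1})$ when $k$ is replaced by $k+1$. Hence $|g_k(w)|+|g'_k(w)|\le CS$ on $J\cap\Pi_{k+1}$, and these sets cover $J$. It follows that $|A_{u,w}|\le CS$ for all $w\in J$.

Since $\eps^2\|P_k-P_p\|\le CS$, we also have $\eps|P_p^\perp z_w|\le CS$ on $J$. So $|z_w\wedge z_{w'}|\le CS$, and \eqref{e.chen} gives $|A_{w,w'}|\le CS$ for all $w\le w'$ in $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.exp}]
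Let $M\ge2$ be a power of two. Let $\rho$ be the stopping partition in which each interval ends as soon as its size exceeds $M\eps$, or at $N$. Then $\sum_{I\in\rho}m(I)\le V(M\eps)+1$.

Take a family of intervals $J$ as in the definition of $V(\eps)$. Those of size greater than $M\eps$ contribute at most $V(M\eps)$. Each of the others starts in $[s,t)$ for some $I=[s,t]\in\rho$. For each $I$ at most one of them reaches $t$, and that one lies in the union of $I$ and the next interval, if there is one. These contribute at most $2V(M\eps)+1$. To the rest we apply Lemma \ref{l.needle} at the scales $\eps'=\eps/2,\eps,\dots,M\eps/4$. Thus
$$
V(\eps)\le3V(M\eps)+1+C\sum_{\eps'}\sum_{I\in\rho}W_{\eps'}(I).
$$
Lemma \ref{l.W} applies at each $\eps'$, with $2M$ in place of $M$. Using \eqref{e.hm}, we get
$$
\E V(\eps)\le C(\log M)^2\,\E V(M\eps)+C_M(1+\Gamma).
$$
Choose $M$ with $C(\log M)^2\le M^\theta$. Since $V(\eps)=0$ for $\eps\ge1$, iteration gives the result.
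\end{proof}

Apply the proposition with $\theta/2$ and sum over dyadic $\eps$. We obtain
\begin{equation}\label{e.EN}
\E N_\theta(Z)\le C_\theta(1+\Gamma).
\end{equation}

\subsection{Localisation.}

It remains to pass from bounds in probability to bounds in mean. The argument is of John--Nirenberg type.

\begin{proof}[Proof of Theorem \ref{t.var}]
Given a random partition $\pi$, take $Z_n=X_{\tau_n}$ with the filtration $(\F_{\tau_n})$. Each $\Lambda(\rho)$ is $a^\pi-a^{\pi'}$ for a random partition $\pi'$. So these variables are bounded in probability, uniformly in $\pi$ and $\rho$. The same holds for $\max_n|A_{0,n}|$: let the first interval of $\rho$ end when $|A_{0,n}|$ first exceeds a given level, and let the others be single steps. It therefore holds for $\|[0,N]\|$.

Fix $\delta>0$. After dividing $X$ by a constant $K\ge1$ which depends on $\delta$, we may assume that for all $\pi$ and $\rho$,
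$$
\PP(|\Lambda(\rho)|>1)\le\delta,\qquad\PP(\|[0,N]\|>1)\le\delta.
$$
The division reduces $N_\theta$ by a factor of at most $K^{2+\theta}$. Put
$$
p_n=\operatorname*{ess\,sup}_{\rho\supset\{0,\dots,n\}}\PP\big(|\Lambda(\rho)|>1\mid\F_n\big).
$$
Let $\nu$ be the first $n$ at which $p_n>\half$ or $\|[0,n]\|>1$, with $\nu=\infty$ if there is none. Partitions containing $\{0,\dots,n\}$ can be pasted along events of $\F_n$. So $p_n$ is the increasing limit of a sequence of these conditional probabilities. Pasting the corresponding partitions along the events $\{\nu=n\}$ gives $\E[p_\nu;\,\nu<\infty]\le\delta$. Hence $\PP(\nu<\infty)\le3\delta$.

Let $Z'_0=Z_0$. For $n\ge1$ let $Z'_n=Z_n$ if $n<\nu$, and $Z'_n=Z'_{n-1}$ otherwise. Then $Z'$ is adapted and has size at most one. We show that its constant $\Gamma'$ is at most $4$.

Fix $\rho$. Let $\Lambda'(u,v)$ be the sum of the areas of $Z'$ over the intervals into which $\rho$ cuts $[u,v]$. Inserting one cut, or increasing $v$ by one, changes this by at most $\half$. Let $\sigma_0=0$. Let $\sigma_{j+1}$ be the first $n>\sigma_j$ with $|\Lambda'(\sigma_j,n)|>1$, or $\infty$ if there is none. If $\sigma_{j+1}$ is finite then $\sigma_{j+1}<\nu$, because $Z'$ moves at that time.

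Let $\rho_j$ contain all the points up to $\sigma_j$, then the points of $\rho$ up to $\sigma_{j+1}$, then all the points from $\sigma_{j+1}$ on. If $\sigma_{j+1}$ is finite, then $|\Lambda(\rho_j)|>1$. Since $p_n\le\half$ for $n<\nu$, it follows that
$$
\PP(\sigma_{j+1}<\infty)\le\half\,\PP(\sigma_j<\infty).
$$
So the number $j^*$ of finite $\sigma_j$ with $j\ge1$ has mean at most one. As $|\Lambda'(0,N)|\le2(j^*+1)$, we get $\Gamma'\le4$.

Finally $Z'=Z$ when $\nu=\infty$. By \eqref{e.EN},
$$
\PP\big(N_\theta(X^\pi)>R\big)\le3\delta+5C_\theta/R
$$
for all $\pi$ and $R>0$. As $\delta$ was arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Homeomorphic flows}\label{app.hom}

The idea is to apply the a priori estimate to the logarithm of the derivative of the flow.

\begin{proof}[Proof of Proposition \ref{p.lip}]
Each $E_{s,t}$ is a $C^1$ diffeomorphism, and so is $\Phi^D_{s,t}$. Fix a point $y$ and a unit vector $\zeta$. The pair $\big(\Phi^D_{s,t}(y),D\Phi^D_{s,t}(y)\zeta\big)$ is obtained by the same scheme from the vector fields $(f_i(z),Df_i(z)\zeta)$. This is because lifting vector fields to the tangent bundle commutes with brackets.

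In the coordinates $u=\zeta/|\zeta|$ and $r=\log|\zeta|$ these fields become
$$
g_i(z,u,r)=\Big(f_i(z),\ Df_i(z)u-\langle u,Df_i(z)u\rangle u,\ \langle u,Df_i(z)u\rangle\Big).
$$
Multiply the last two components by a smooth cut-off in $u$ which equals one near the unit sphere. This gives vector fields in $\lip(1+\alpha)$ on $\R^{2e+1}$. They are tangent to $\{|u|=1\}$, so their brackets there are unchanged.

Proposition \ref{p.apriori} therefore applies. Its last component gives, for $I=[s,t]$,
$$
\Big|\log|D\Phi^D_{s,t}(y)\zeta|\Big|\le C\big(|x_I|+|A_I|+\omega(I)\big).
$$
By \eqref{e.sum} the right side is bounded in terms of $N_\theta(x,A)$. So the derivative and its inverse are bounded, uniformly in $y$, $s$ and $t$.
\end{proof}

\end{document}
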